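\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Fil}{{\rm Fil}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ee}{\mathbf{e}}

\title{Canonical coordinates and the generic Torelli theorem for hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We show that a generic hypersurface of degree $d$ in $\mathbb{P}^n$, over a finitely generated field of any characteristic not dividing $d$, is determined up to Frobenius twist by its rational $\ell$-adic cohomology, hence by the numbers of points of its specializations. This holds for all $d\geq4$ and $n\geq2$, apart from quartic curves and surfaces, and for cubics outside an explicit finite list of dimensions. It extends the generic Torelli theorem of Donagi, Cox--Green and Voisin to positive characteristic. Isogenies of $p$-power degree are controlled by a stability theorem for the infinitesimal variation of Hodge structure.
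\end{abstract}

\section{Introduction}

Let $X_f\subset\mathbb{P}^n$, $n\geq2$, be the smooth hypersurface defined by a form $f$ of degree $d\geq3$. Over $\mathbb{C}$, the generic Torelli problem asks whether a very general $X_f$ is determined, among smooth hypersurfaces of the same degree and dimension, by the Hodge structure on $H^{n-1}(X_f,\mathbb{Q})_{\rm prim}$. The answer is negative for
\begin{equation}\label{five}
(d,n)=(3,2),\ (3,3),\ (3,5),\ (4,2),\ (4,3).
\end{equation}
Indeed, the Hodge structure of a cubic surface is trivial. In the other four cases the period map dominates a Shimura variety, and Hecke correspondences give counterexamples. The following is known in the positive direction.

\begin{theo}\label{theoknown}
Let $n\geq3$. The generic Torelli theorem holds over $\mathbb{C}$ if $d\nmid n+1$ and $(d,n)\neq(3,3)$, if $d\mid n+1$ and $d$ is large enough, and if $(d,n)=(5,4)$.
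\end{theo}

The first case is due to Donagi \cite{donagi}, except for a series of sextics, treated by Cox and Green \cite{coxgreen}, and a series of quartics, treated by Voisin \cite{voisin} in large dimension and by Lin and Zhang \cite{linzhang} in general. The other two cases are due to Voisin \cite{voisin}, \cite{quintic}.

In this paper we replace $\mathbb{C}$ by a finitely generated field $K$ of characteristic $p\geq0$, and the Hodge structure by the Galois representation. We say that $X_f$ is {\it generic} if it maps to the generic point of the moduli space over the prime field. This is the case if the coefficients of $f$ are algebraically independent. For $p>0$ and $e\in\mathbb{Z}$, let $f^{(e)}$ be the form over $\overline K$ obtained by raising the coefficients of $f$ to the power $p^e$. \'Etale cohomology cannot distinguish $X_f$ from its Frobenius twists $X_{f^{(e)}}$. Our main result says that there is no other ambiguity.

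\begin{theo}\label{theomain}
Assume that $(d,n)$ is not in the list (\ref{five}), and that $n+1\notin\{9,12,\ldots,75\}$ if $d=3$. Let $K$ be a finitely generated field whose characteristic $p\geq0$ does not divide $d$, and let $\ell\neq p$ be a prime. Let $X_f,\,X_{f'}\subset\mathbb{P}^n_K$ be smooth of degree $d$, with $X_f$ generic. Suppose that the representations
$$H^{n-1}(X_{f,\overline K},\mathbb{Q}_\ell)_{\rm prim}\quad{\rm and}\quad H^{n-1}(X_{f',\overline K},\mathbb{Q}_\ell)_{\rm prim}$$
of the absolute Galois group of $K$ have isomorphic semisimplifications. Then, over $\overline K$, the hypersurface $X_{f'}$ is projectively equivalent to $X_f$ if $p=0$, and to $X_{f^{(e)}}$ for some $e\in\mathbb{Z}$ if $p>0$.
\end{theo}

No genericity is required of $X_{f'}$, and there is no lower bound on $p$. For example, the theorem applies to cubic and quintic threefolds in characteristic $2$. By the trace formula and the Chebotarev density theorem, it has the following elementary form.

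\begin{coro}
Let $(d,n)$ be as in Theorem \ref{theomain}. Consider two families of smooth hypersurfaces of degree $d$ in $\mathbb{P}^n$ over an integral scheme $Z$ of finite type over $\mathbb{Z}[1/d]$, the generic fiber of the first being a generic hypersurface. If the two fibers over each closed point of $Z$ have the same number of rational points, the geometric generic fibers are isomorphic, up to Frobenius twist in positive characteristic.
\end{coro}

\begin{rema}{\rm
One expects the conclusion of Theorem \ref{theomain} to hold for all pairs outside (\ref{five}) and all $p$. We do not prove this for the $23$ families of cubics excluded above, where our estimates are too weak, nor when $p$ divides $d$, where the Jacobian ring is no longer an Artinian complete intersection.}
\end{rema}

Let us describe the proof. Put $N=n+1$, let $S$ be the polynomial ring in $X_0,\ldots,X_n$, and let $R_f=S/J_f$ be the Jacobian ring of $f$. Define $a$ by $1\leq a\leq d$ and $a\equiv-N$ mod $d$. The multiplication map
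$$\mu_f:R^a_f\otimes R^d_f\rightarrow R^{a+d}_f$$
is one of the components of the infinitesimal variation of Hodge structure of $X_f$. Over $\mathbb{C}$, an isomorphism of rational variations of Hodge structure can be differentiated, and gives $\mu_f\cong\mu_{f'}$. This step breaks down in characteristic $p$. Our hypothesis provides only an isogeny between two $F$-crystals, whereas $\mu_f$ is an invariant of the reduction of the crystal modulo $p$. We get around this with the following result.

\begin{theo}\label{theostable}
Assume that $(d,n)$ is not in the list (\ref{five}) and that $p\nmid d$. For $f$ in a dense Zariski open set, the tensor $\mu_f$ is stable under $\SL(R^a_f)\times\SL(R^d_f)\times\SL(R^{a+d}_f)$.
\end{theo}

In suitable bases, an isogeny raises the canonical coordinates of an ordinary crystal to various powers of $p$. A comparison of two intersection multiplicities shows that, unless these powers are all equal, they contradict the stability of $\mu_f$ or $\mu_{f'}$. Hence $\mu_{f'}$ is a Frobenius twist of $\mu_f$. It then remains to recover $f$ from $\mu_f$.

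\begin{theo}\label{theorec}
Let $(d,n)$ be as in Theorem \ref{theomain} and assume $p\nmid d$. For $f$ in a dense Zariski open set, every smooth $X_{f'}$ with $\mu_{f'}\cong\mu_f$ is projectively equivalent to $X_f$.
\end{theo}

When $d\mid n+1$, the proof in \cite{voisin} uses the higher order variation of Hodge structure, and the first order statement is left open there. By the reduction explained in \cite[Section 1.1]{voisin}, Theorem \ref{theorec} also gives the generic Torelli theorem for rational Hodge structures for all pairs $(d,n)$ of Theorem \ref{theomain}. It thus contains Theorem \ref{theoknown}.

Several of our ideas have antecedents. Recovering the polynomial structure from quadratic relations of small rank goes back to \cite{donagi} and \cite{coxgreen}, and specialization is used for the same purpose in \cite{voisin}. The effect of $p$-power isogenies on Serre--Tate coordinates is exploited in \cite{shankar}. Stability was used by Langton \cite{langton} to prove the uniqueness of a lattice, and our inequality (\ref{eqflock}) is close in spirit to the Frobenius flocks of \cite{flocks}. The measures of Section \ref{secmono} are relatives of those of Norin \cite{norin} and Pebody \cite{pebody}.

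Section \ref{secjac} collects what we need about Jacobian rings and sets up a specialization to the Fermat polynomial. Theorem \ref{theostable} is proved in Section \ref{secstable} and Theorem \ref{theorec} in Section \ref{secpoly}. Section \ref{secproof} introduces canonical coordinates and completes the proof of Theorem \ref{theomain}.

\section{Jacobian rings in characteristic prime to $d$}\label{secjac}

We work over an algebraically closed field $k$ of characteristic not dividing $d$, and denote by $U\subset S^d$ the set of smooth forms. For $f\in U$, the ring $R=R_f$ is an Artinian complete intersection with socle in degree $\sigma=N(d-2)$. By Macaulay duality, an element of $R^i$ killed by $S^j$ is zero if $i+j\leq\sigma$. Put $r_i=\dim R^i$ and $m=r_d$. The map $\mathfrak{gl}_N\rightarrow J_f^d$ is bijective, so $\GL_N$ acts on $U$ with finite \'etale stabilizers, and the moduli space $U/\GL_N$ has dimension $m$. From now on we exclude the pairs (\ref{five}), which amounts to assuming
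\begin{equation}\label{eqsigma}
\sigma\geq2d-1,\qquad\sigma>a+d.
\end{equation}

\subsection{Infinitesimal variation and the symmetrizer lemma}

The description of Carlson and Griffiths \cite{cagri} remains valid in our setting.

\begin{lemm}\label{leivhs}
For $X=X_f$ and $0\leq q\leq n-1$, there are isomorphisms $R^{(q+1)d-N}\cong H^q(X,\Omega_X^{n-1-q})_{\rm prim}$ under which cup product with the Kodaira--Spencer class of $g\in S^d$ is, up to sign, multiplication by $g$.
\end{lemm}
\begin{proof}
As $d$ is invertible, $T=T_{\mathbb{P}^n}(-\log X)$ is the kernel of the surjection $\mathcal{O}(1)^N\rightarrow\mathcal{O}(d)$ given by the partial derivatives of $f$. Let $\varepsilon\in H^1(T(-d))$ be the extension class. The Koszul complex resolves $\Omega^{n-q}(\log X)=\bigwedge^qT\otimes\mathcal{O}(d-N)$ on the right by sums of line bundles. It shows that $P\mapsto P\varepsilon^q$ identifies $R^{(q+1)d-N}$ with $H^q(\Omega^{n-q}(\log X))$. The residue identifies the latter with the primitive cohomology, again because $d$ is invertible. Finally, the deformation of the pair $(\mathbb{P}^n,X)$ defined by $g$ has class $g\varepsilon$, and contraction commutes with the residue up to sign.
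\end{proof}

Part (b) of the next lemma is the symmetrizer lemma of \cite{donagi}, \cite{dongreen}. The proof works over any field.

\begin{lemm}\label{lesym}
Let $1\leq i\leq j\leq d$ and $i\leq a$.

(a) If $c\leq\sigma-d+1$, a linear map $h:S^b\rightarrow R^c$ such that $xh(yP)=yh(xP)$ for $x,y\in S^1$ and $P\in S^{b-1}$ is multiplication by a unique element of $R^{c-b}$.

(b) $R^{j-i}$ is the space of linear maps $h:R^i\rightarrow R^j$ with $Ph(Q)=Qh(P)$ for all $P,Q\in R^i$.

(c) Let $D_1:S^i\rightarrow R^i$, $D_2:S^j\rightarrow R^j$, $D_3:S^{i+j}\rightarrow R^{i+j}$ be linear maps with $D_3(PQ)=D_1(P)Q+PD_2(Q)$. Then $D_1=\xi+c_1$, $D_2=\xi+c_2$, $D_3=\xi+c_1+c_2$ for a derivation $\xi\in\mathfrak{gl}_N$ and scalars $c_1,c_2$.
\end{lemm}
\begin{proof}
By the Koszul resolution of $R$, the module ${\rm Ext}^e_S(k,R)$ is concentrated in degree $\sigma-e(d-1)$. In (a), the map $h$ defines a homomorphism $\mathfrak m^b\rightarrow R$ of degree $c-b$, where $\mathfrak m$ is the irrelevant ideal. It extends to $S$ because ${\rm Ext}^1_S(k,R)$ vanishes in degrees $<c$. In (b), the element $xh(yP)-yh(xP)\in R^{j+1}$ is killed by $S^i$. It is therefore zero by (\ref{eqsigma}), and (a) applies.

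For (c), fix $x,y\in S^1$ and put $\omega_e(P)=xD_e(yP)-yD_e(xP)$. Computing $D_3(xyPQ)$ in two ways gives
$$Q\,\omega_1(P)=P\,\omega_2(Q)\qquad(P\in S^{i-1},\ Q\in S^{j-1}).$$
As $i+j<\sigma$, Macaulay duality shows that $\omega_1$ satisfies the hypothesis of (a). So $\omega_1$, and then $\omega_2$, is multiplication by an element $\omega(x,y)\in R^2$. This element is alternating and bilinear in $x,y$, and $z\omega(x,y)+x\omega(y,z)+y\omega(z,x)=0$. Since ${\rm Ext}^2_S(k,R)$ vanishes in degree $0$, we get $\omega(x,y)=x\xi(y)-y\xi(x)$ with $\xi\in\mathfrak{gl}_N$. Now apply (a) to $D_1-\xi$ and $D_2-\xi$.
\end{proof}

\subsection{Two properties of general polynomials}

The Mather--Yau theorem fails for special forms in positive characteristic. We use part (a) of the following lemma instead.

\begin{lemm}\label{legeneral}
For general $f$, the following hold.

(a) If $f'\in U$ and $J_{f'}=J_f$, then $f'$ is proportional to $f$.

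(b) There are no subspaces $E\subset(S^1)^*$ and $W\subset S^1$ of the same dimension $j$, with $0<j<N$, such that $\partial_uf\in{\rm Sym}^{d-1}W$ for all $u\in E$.
\end{lemm}
\begin{proof}
(a) Write $\nabla f'=A\nabla f$ with $A$ a constant matrix. Then $A\cdot{\rm Hess}(f)$ is symmetric. By Euler's formula, it suffices to show that this forces $A$ to be scalar. This is an open condition on $f\in S^d$, so we need only one example. For a monomial $\gamma$, let $H_\gamma$ be the coefficient of $\gamma$ in ${\rm Hess}(f)$. As $AH_\gamma$ is symmetric, $A$ preserves the image of $H_\gamma$. If $H_\gamma=E_{ij}+E_{ji}$, then moreover $A_{ii}=A_{jj}$.

For $d\geq4$, take $f=\sum_{i\in\mathbb{Z}/N}X_i^{d-2}X_{i+1}X_{i+2}$. The monomials $\gamma=X_i^{d-2}$ show that $A$ is diagonal with equal entries.

For $d=3$ and $N\geq5$ odd, take $f=X_0(X_1X_2+X_3X_4+\cdots)$. The matrices $H_{X_i}$, $i>0$, show that $A-A_{00}$ kills the basis vector $\ee_0$ and has image in $k\ee_0$. It also preserves the image $\langle\ee_1,\ldots,\ee_n\rangle$ of $H_{X_0}$, so it is zero.

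For $d=3$ and $N=2h\geq8$, take $f=\sum_{i\in\mathbb{Z}/h}Y_iZ_iY_{i+1}$, and let $y_i,z_i$ be the basis vectors. The $H_{Z_i}$ show that, after subtracting a scalar, $Ay_i=0$ for all $i$. Then $H_{Y_i}$ and $H_{Y_{i+1}}$ give $Az_i\in\langle y_{i-1},y_{i+1}\rangle\cap\langle y_i,y_{i+2}\rangle=0$.

(b) In suitable coordinates, $E=\langle\partial_i,\ i\in I\rangle$ and $W=\langle X_h,\ h\notin I'\rangle$. The orbit of $(E,W)$ has dimension $2j(N-j)-e^2$, where $e=|I\cap I'|$. We show that the number of conditions on $f$ is larger. The coefficients of the $j(N-j)$ monomials $X_iX_{i'}^{d-1}$, with $i\in I$ and $i'\in I'$, must vanish. So must those of the monomials $X_iX_{i'}X_h^{d-2}$ with $i,i',h$ distinct. The pairs $\{i,i'\}$ with $i\neq i'$ are the edges of a nonempty graph which is not complete, and their number $g$ is at least $j(N-j)-e^2$. If $d=3$, there are more than $(N-2)g/3\geq g$ monomials of the second kind. If $d\geq4$ there are $(N-2)g$, which exceeds $g$ unless $N=3$. In that case $d\geq5$, and $X_iX_{i'}^2X_h^{d-3}$ gives one more condition.
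\end{proof}

\subsection{Specialization to the Fermat polynomial}\label{secfermat}

Let $\KK=k((t))$, with its valuation $v$. We say that $f$ is {\it close to Fermat} if it has coefficients in $k[[t]]$ and reduces to $\frac1d\sum X_i^d$. Every dense constructible subset of $U$ contains such an $f$, as one sees by taking a general line through the Fermat polynomial. Finite extensions of $\KK$ are again fields of Laurent series, so we may assume that any finite set of data attached to $f$ is defined over $\KK$.

Let $f$ be close to Fermat, and put
$$B=k[X_0,\ldots,X_n]/(X_0^{d-1},\ldots,X_n^{d-1}).$$
The monomials which are nonzero in $B$ will be called {\it reduced}. They form a basis of $R=R_f$. Fix $\epsilon_0,\ldots,\epsilon_n\in(0,1/\sigma)$ such that $1,\epsilon_0,\ldots,\epsilon_n$ are linearly independent over $\mathbb{Q}$. For a nonzero homogeneous element $P=\sum c_\mu X^\mu$ of $R$, written in this basis, put
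$$v(P)=\min_\mu\,(v(c_\mu)+\epsilon\cdot\mu).$$
The minimum is attained only once. So $P$ has a {\it leading term} $ct^eX^\mu$, with $c\in k^*$, and a {\it leading monomial} $X^\mu$. One has $v(PQ)\geq v(P)+v(Q)$, and the associated graded ring is $B[t,t^{-1}]$. In particular, leading terms multiply whenever their product is nonzero in this ring.

A basis $(P_h)$ of a normed $\KK$-vector space is {\it orthogonal} if $v(\sum c_hP_h)=\min v(c_hP_h)$. In finite dimension, any two norms have a common orthogonal basis, and subspaces have orthogonal complements \cite[\S1]{bruhat}. Splitting off the kernels, one gets the same statement for two seminorms. Note that a subspace of $R^i$ of dimension $e$ has exactly $e$ leading monomials.

\section{Stability of the infinitesimal variation}\label{secstable}

\subsection{Weights on monomials}\label{secmono}

We write $\overline w$ for the mean of a function $w$ on a finite set.

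\begin{prop}\label{proweights}
Let $w_1,w_2,w_3$ be real functions on the reduced monomials of degrees $a$, $d$, $a+d$. Assume that $w_3(\alpha\beta)\geq w_1(\alpha)+w_2(\beta)$ whenever $\alpha\beta$ is reduced, and that $\overline w_3\leq\overline w_1+\overline w_2$. Then there are $w\in\mathbb{R}^N$ and constants $c_1$, $c_2$, $c_3=c_1+c_2$ such that $w_j(X^\mu)=w\cdot\mu+c_j$.
\end{prop}

We begin with a lemma which corresponds to the case of two variables.

\begin{lemm}\label{lehex}
Let $L_1,L_2,L_3\geq0$ be integers with even sum, satisfying the triangle inequalities. Let $\mathcal H$ be the set of $P\in\mathbb{Z}^3$ with $0\leq P_j\leq L_j$ and $\sum P_j=\frac12\sum L_j$. There is a probability measure on $\mathcal H$ for which each $P_j$ is uniform on $\{0,\ldots,L_j\}$, and which charges every point, except possibly $(1,1,1)$ when $L_1=L_2=L_3=2$.
\end{lemm}
\begin{proof}
The tensor product of the representations ${\rm Sym}^{L_j}\mathbb{C}^2$ of ${\rm SU}(2)$ contains an invariant unit vector. Its coordinates $c_P$ in the orthonormal weight basis are indexed by $\mathcal H$. By Schur's lemma, the measure $|c_P|^2$ has uniform marginals.

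Call two points adjacent if they differ by a root $\ee_i-\ee_j$. Then $\mathcal H$ is the set of vertices of a convex polygon tiled by small triangles, or else of a segment or a point. The invariant vector is killed by the raising and lowering operators. For each small triangle of the plane with at least two vertices in $\mathcal H$, this gives a linear relation with nonzero coefficients between the $c_P$ at these vertices. Two adjacent zeros of $c$ would therefore force $c=0$. A zero on the boundary would have an adjacent zero. So the zeros of $c$ are interior and pairwise nonadjacent.

It suffices to show that each nonexceptional $P$ is charged by some measure with uniform marginals. Suppose that $P$ is charged by none. By linear programming duality, there is a function $\Delta(Q)=\sum u_j(Q_j)\geq0$ on $\mathcal H$ with $\sum\overline u_j=0$ and $\Delta(P)>0$. It vanishes wherever $c\neq0$, so $P$ is interior and $\Delta$ vanishes at its neighbors. Let $\rho$ be a root with $P+2\rho\in\mathcal H$. The alternating sum of $\Delta$ over the six neighbors of the interior point $P+\rho$ is zero, whence $\Delta(P+2\rho)\geq\Delta(P)$. Iterating, we find that $c$ vanishes at all points of $\mathcal H$ congruent to $P$ modulo $2$.

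Thus each point $Q$ with $c_Q\neq0$ satisfies $Q_j\equiv P_j$ mod $2$ for exactly one $j$. As $L_j\geq2$, each of these three events has probability at least $1/3$, with equality only if $L_j=2$. So we are in the exceptional case.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proweights}]
Encode a pair $(\alpha,\beta)$ with $\alpha\beta$ reduced by the $3\times N$ table whose rows are the exponents of $\alpha$, $\beta$ and $\prod X_i^{d-2}/\alpha\beta$. We obtain all tables of nonnegative integers with column sums $d-2$ and row sums $a$, $d$, $\sigma-a-d$. We will show that the nonnegative function $\Delta=w_3(\alpha\beta)-w_1(\alpha)-w_2(\beta)$ vanishes on all tables.

A {\it move} consists in changing two columns while keeping their sum $(b_1,b_2,b_3)$. Any two tables are joined by moves. The possible outcomes for given columns form a set $\mathcal H$ as in Lemma \ref{lehex}, with $L_j=\min(b_j,2d-4-b_j)$. Consider the Markov chain which picks two columns at random and resamples them with the measure of that lemma. Each row then evolves by a Markov chain of its own, which resamples two entries uniformly. This chain is symmetric and irreducible. Hence, for a stationary measure of the chain on tables, each row is uniformly distributed. The mean of $\Delta$ for this measure is $\overline w_3-\overline w_1-\overline w_2\leq0$, so $\Delta$ vanishes on its support.

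The support is closed under all moves, except possibly, when $d=5$, those which produce two columns equal to $u=(1,1,1)$. So we are done if $d\neq5$. Let $d=5$, and let $T_0$ be the table, if there is one, all of whose columns are $u$. Consider an exceptional move in the presence of a third column $y\neq u$. There is a root $\rho$ with $y+\rho\geq0$ and $y+\rho\neq u$. We first move the two columns to $(u+\rho,u-\rho)$, and then use the nonexceptional moves
$$(u+\rho,\,u-\rho,\,y)\rightarrow(u,\,u-\rho,\,y+\rho)\rightarrow(u,\,u,\,y).$$
The neighbors of $T_0$ are also joined to each other by nonexceptional moves. So the support contains every table other than $T_0$. For $\pi\in\mathfrak S_3$, add $\ee_{\pi(j)}-\ee_j$ to the $j$-th row of $T_0$, for $j=1,2,3$. The alternating sum of $\Delta$ over the six resulting tables is zero, so $\Delta(T_0)=0$ as well.

The vanishing of $\Delta$ says that the maps $D_j(X^\mu)=w_j(X^\mu)X^\mu$ satisfy the Leibniz rule in the Fermat ring over $\mathbb{R}$. We conclude by Lemma \ref{lesym}(c).
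\end{proof}

\subsection{Proof of Theorem \ref{theostable}}

Call decreasing filtrations on $R^a$, $R^d$, $R^{a+d}$ {\it compatible} if $\Fil^bR^a\cdot\Fil^cR^d\subset\Fil^{b+c}R^{a+d}$. When $a=d$, the first two filtrations may differ. Let $\overline w_1,\overline w_2,\overline w_3$ be their mean weights. By the Hilbert--Mumford criterion, $\mu_f$ is stable if and only if compatible filtrations always satisfy
\begin{equation}\label{eqHM}
\overline w_1+\overline w_2\leq\overline w_3,\quad\hbox{with equality only if each filtration has a single jump.}
\end{equation}
Stability is an open condition. If the theorem is false, we thus find $f$ close to Fermat, satisfying Lemma \ref{legeneral}(b), and compatible filtrations over $\KK$ which violate (\ref{eqHM}).

For a reduced monomial $\alpha$, let $w_j(\alpha)$ be the largest $c$ such that $\alpha$ is a leading monomial of $\Fil^c$ in the $j$-th space. These functions satisfy the hypotheses of Proposition \ref{proweights}. So $w_j(X^\mu)=w\cdot\mu+c_j$, and the entries of $w$ are not all equal. We denote this expression by $w_j(\mu)$, also for nonreduced $\mu$, and put $\Fil^c=\Fil^{\lceil c\rceil}$ for real $c$.

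\begin{lemm}\label{lelift}
There is a basis $(x_i)$ of $S^1\otimes\KK$ with $v(x_i-X_i)>\epsilon_i$ such that, in each of the three spaces, $x^\mu\in\Fil^{w_j(\mu)}$ for all $\mu$.
\end{lemm}
\begin{proof}
Start with $x_i=X_i$. The span of the reduced monomials of weight $<w_j(\mu)$ is an orthogonal complement to $\Fil^{w_j(\mu)}$. Let $E_j(\mu)$ be the component of $x^\mu$ in this span. Then
$$\eta=\min_{j,\mu}\,(v(E_j(\mu))-\epsilon\cdot\mu)>0.$$
If $\eta$ is finite, write $\eta=e+\epsilon\cdot u$ with $e\in\mathbb{Z}$, $u\in\mathbb{Z}^N$. Let $t^eD_j(X^\mu)$ be the leading term of $E_j(\mu)$ when the minimum is attained at $(j,\mu)$, and $0$ otherwise. Then $D_j(X^\mu)\in kX^{\mu+u}$ and $w\cdot u<0$.

By compatibility, $E_3(\mu+\nu)$ is the projection of $x^\nu E_1(\mu)+x^\mu E_2(\nu)-E_1(\mu)E_2(\nu)$. On the associated graded ring this projection fixes $X^{\mu+\nu+u}$, because $w\cdot u<0$. So the $D_j$ satisfy the Leibniz rule in $B$. As $u\neq0$, Lemma \ref{lesym}(c) gives $D_j=cX_h\partial_i$ with $u=\ee_h-\ee_i$. Replacing $x_i$ by $x_i-ct^ex_h$ increases $\eta$. The possible values of $\eta$ lie in finitely many cosets of $\mathbb{Z}$, so the process stops or converges.
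\end{proof}

Let $I$ be the set of indices where $w$ is maximal, and let $W=\langle x_i,\ i\in I\rangle$. For $i\in I$, expand $x_i^{d-1}\in R^{d-1}$ in the reduced monomials in the $x_h$. Write the result as $g_i+g_i'$, where $g_i$ collects the terms in ${\rm Sym}^{d-1}W$. By Lemma \ref{lelift}, $x_hg_i'\in\Fil^cR^d$ for all $h$, where $c=w_2((d-1)\ee_i+\ee_h)$. If $g_i'\neq0$, choose $h$ such that $X_h$ does not kill its leading monomial. Then the leading monomial of $x_hg_i'$ has weight $<c$, which is absurd.

So the polynomials $x_i^{d-1}-g_i$, $i\in I$, are independent elements of $J_f^{d-1}\cap{\rm Sym}^{d-1}W$. This contradicts Lemma \ref{legeneral}(b) and proves Theorem \ref{theostable}. \qed

\section{Uniqueness of the polynomial structure}\label{secpoly}

In this section $(d,n)$ is as in Theorem \ref{theomain}, and $l=\gcd(d,N)=\gcd(d,a)$. The main step toward Theorem \ref{theorec} is the following.

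\begin{prop}\label{propoly}
Let $f$ be close to Fermat, let $f'\in U(\KK)$, and put $R=R_f$, $R'=R_{f'}$. Let $\phi:R'^{\,l}\rightarrow R^l$ and $\phi_2:R'^{\,2l}\rightarrow R^{2l}$ be linear isomorphisms with $\phi(P)\phi(Q)=\phi_2(PQ)$. Then, up to a scalar, $\phi$ is induced by a linear change of variables.
\end{prop}

We may assume $l\geq2$. Put $V_1=R'^{\,1}$, $V_2=R'^{\,l-1}$ and $r=r_{l-1}=\dim V_2$. For $x\in V_1$ and $P\in V_2$, we write $xP$ for $\phi(xP)\in R^l$. Thus
\begin{equation}\label{eqminor}
(xP)(yQ)=(xQ)(yP)\quad{\rm in}\ R^{2l}.
\end{equation}
Our aim is to show that the ratio $yP/xP$ has a leading term independent of $P$, apart from few exceptions. Their number will be bounded by
$$\kappa=0\ \ {\rm if}\ l<\tfrac d2,\qquad\kappa=1\ \ {\rm if}\ l=\tfrac d2,\qquad\kappa=\tbinom N2\ \ {\rm if}\ l=d\geq4,\qquad\kappa=\tfrac r5\ \ {\rm if}\ l=d=3.$$
When $l=d\geq4$, put $s=\binom{N+d-3}{d-1}$ and $\kappa_3=\binom{N+1}3$. Then $r-r_{d-2}=s-N$. If $d=4$, then $N\geq8$ and $s=\kappa_3\geq3\kappa$. If $d\geq5$, then $s\geq\kappa_3+\binom{N+1}4\geq\frac72\kappa$. In both cases
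\begin{equation}\label{eqs}
s>2\kappa+3N-2.
\end{equation}
For every value of $l$, one checks that
\begin{equation}\label{eqkappa}
3\kappa<r,\qquad r-2\kappa>r_{l-2}.
\end{equation}

We will use the Clements--Lindstr\"om theorem \cite{clements}: among sets of monomials of $B^i$ of given cardinality, the initial segment for the lexicographic order has the fewest multiples in each $B^j$, and these multiples form an initial segment. By Macaulay duality, it also has the largest annihilator in each degree, and this annihilator is an initial segment.

\subsection{Pencils of linear forms}

Fix independent $x,y\in V_1$. If $l<d$, they act injectively on $V_2$. If $l=d$, the kernel of $x$ on $V_2$ is dual to $(R'/x)^{\sigma-d+1}$. As $R'/x$ is a quotient of a complete intersection in $N-1$ variables with socle in degree $\sigma-d+2$, this kernel has dimension $\leq N-1$. In the same way, the common kernel of $x$ and $y$ is zero if $d\geq4$, and has dimension $\leq1$ if $d=3$.

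Choose a basis $(P_h)$ of $V_2$ orthogonal for both $P\mapsto v(xP)$ and $P\mapsto v(yP)$, and discard the vector in the common kernel if there is one. Let $\alpha_h$ and $\beta_h$ be the leading monomials of $xP_h$ and $yP_h$, when these are nonzero. By orthogonality, the $\alpha_h$ are distinct, and so are the $\beta_h$. Let $\tau_h$ be the quotient of the leading term of $yP_h$ by that of $xP_h$, the values $0$ and $\infty$ being allowed. Order the indices so that $v(\tau_h)$ is nondecreasing and equal values of $\tau_h$ are consecutive.

A {\it cut} is a partition of the indices into an initial segment $L$ and a final segment $H$ which does not separate equal values of $\tau_h$. For any cut,
\begin{equation}\label{eqcut}
\alpha_h\beta_{h'}=0\ \ {\rm in}\ B\qquad(h\in H,\ h'\in L).
\end{equation}
Indeed, otherwise the leading term of $(xP_h)(yP_{h'})$ could not be that of $(xP_{h'})(yP_h)$, contradicting (\ref{eqminor}). We write $\alpha_H$ and $\beta_L$ for the two sets of monomials in (\ref{eqcut}).

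\begin{lemm}\label{lecut}
For any cut, $\min(|L|,|H|)\leq\kappa$. If $d=3$, this minimum is at most $\kappa-1$.
\end{lemm}
\begin{proof}
{\it The case $l<d$.} If $l<d/2$, then $2l\leq d-2$ and no product (\ref{eqcut}) can vanish. If $l=d/2$, a vanishing product has the form $X_i^l\cdot X_i^{l-1}X_j$. One deduces that $\alpha_H$ and $\beta_L$ cannot both have two elements.

{\it The case $l=d\geq4$.} Suppose that the lemma fails. By Clements--Lindstr\"om, there are initial segments $\mathcal A_1,\mathcal A_2$ of $B^d$ with zero product, such that $|\mathcal A_1|+|\mathcal A_2|=r$ and $|\mathcal A_1|\geq|\mathcal A_2|>\kappa$. The number of multiples of $X_0^2$ in $B^d$ is $r-s$, which is less than $r/2$ as $N\geq d$. The number of multiples of $X_0^{d-2}$ is $\kappa$. So $\mathcal A_1$ strictly contains the former and $\mathcal A_2$ strictly contains the latter. It follows that $\mathcal A_1\subset(X_0)$ and $\mathcal A_2\subset(X_0^{d-3})$.

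Put $\overline B=B/(X_0)$. The remaining elements of the two sets form $X_0\mathcal A_1'$ and $X_0^{d-3}\mathcal A_2'$, where $\mathcal A_1'\subset\overline B^{d-1}$ and $\mathcal A_2'\subset\overline B^3$ are nonempty initial segments with zero product and total cardinality $s-\kappa$. The first monomial of $\overline B^3$ kills $b$ monomials of $\overline B^{d-1}$, where
\begin{equation}\label{eqb}
b=\kappa_3-1\ \ {\rm if}\ d\geq5,\qquad b=\kappa+N-4\ \ {\rm if}\ d=4.
\end{equation}

Let $d\geq5$. If $|\mathcal A_2'|=1$, the total is at most $\kappa_3<s-\kappa$. Otherwise $\mathcal A_1'$ is killed by $X_1^3$ and $X_1^2X_2$, so $|\mathcal A_1'|\leq\kappa$. As $\mathcal A_2'$ is killed by $X_1^{d-2}X_2$, we have $|\mathcal A_2'|\leq\kappa+1$. But $2\kappa+1<s-\kappa$.

Let $d=4$. If one of the two sets has at most $N-2$ elements, the total is at most $b+N-2$. Otherwise both contain $X_1X_2^2$ and all the $X_1^2X_h$, $h\geq2$. Both then lie in $X_1\cdot(X_1,X_2)$, and the total is at most $4N$. These two bounds are smaller than $2\kappa\leq s-\kappa$.

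{\it The case $l=d=3$.} Here $N\geq78$ and $r=\binom N2$. Suppose $|L|,|H|>r/5-1$. Every monomial of $\alpha_H$ has a variable in common with every monomial of $\beta_L$. The larger of the two sets has more than $9N$ elements, so some variable, say $X_0$, divides more than $3N$ of them. A cubic monomial prime to $X_0$ has a variable in common with at most $3N$ multiples of $X_0$. Hence $X_0$ divides all the elements of the smaller set. As this set has more than $3N$ elements, $X_0$ also divides all those of the larger one.

Lift $R^3$ to polynomials by means of the reduced monomials. The minors $(xP)(yQ)-(xQ)(yP)$ then lie in $J_f$. As the partial derivatives form a regular sequence, there is an $S$-linear map $\lambda:J_f\rightarrow R$ with $\lambda(\partial_0f)=1$ and $\lambda(\partial_if)=0$ for $i>0$. Let $G\subset R^4$ be spanned by the images of these minors.

For $h\in H$ and $h'\in L$, the minor attached to $P_h,P_{h'}$ is a polynomial with leading monomial $\alpha_h\beta_{h'}$. Dividing it by the $\partial_if$, whose leading terms are the $X_i^2$, we see that $\alpha_h\beta_{h'}/X_0^2$ is a leading monomial of $G$ whenever it is squarefree. Each monomial arises from at most six pairs $(h,h')$. Since $6\binom N4=r\binom{N-2}2$ and $N\geq78$, we get
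$$\dim G\geq\tfrac16\left(\tfrac r5-1\right)\left(\tfrac{4r}5-2N\right)\geq0.199\cdot0.78\,\tbinom N4>\tfrac{12}N\tbinom N4=3\tbinom{N-1}3.$$
By Clements--Lindstr\"om, it follows that
\begin{equation}\label{eqG}
\dim(G\cdot R^5)\geq\tbinom{N-1}8+\tbinom{N-2}8+\tbinom{N-3}8>2\tbinom N8=2r_8.
\end{equation}

On the other hand, let $\mathfrak b\subset R$ be the ideal generated by $xV_2+yV_2$. Take $z\in V_1$ and $T\in V_2$, and form the determinant with rows $x,y,z$ and columns $P,Q,T$. Expand it along the row $x$ and along the column $T$, and apply $\lambda$. This gives $(zT)\cdot G\subset\mathfrak b$, hence $G\cdot R^5\subset\mathfrak b^9$. As Veronese rings are defined by quadrics, $\phi$ extends to a surjective ring homomorphism in degrees divisible by $3$. So $\mathfrak b^9$ is the image of $xR'^{\,8}+yR'^{\,8}$, which contradicts (\ref{eqG}).
\end{proof}

By Lemma \ref{lecut}, the indices split into three consecutive segments $L,C,H$, separated by cuts, where $\tau_h$ has a constant value $\tau(x,y)$ on $C$, and where $|L|$ and $|H|$ both satisfy the bound of the lemma. By (\ref{eqkappa}), $|C|>r_{l-2}$. Our bounds on the kernels show that $\tau(x,y)\neq0,\infty$. So
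$$\tau(x,y)=ct^eX^u,\qquad c\in k^*,\ u\in\mathbb{Z}^N.$$
The denominator of $X^u$ divides the $|C|$ monomials $\alpha_h$, $h\in C$, so it has degree at most $1$. Thus either $u=0$, or $X^u=X_j/X_i$ with $i\neq j$.

\begin{lemm}\label{leroot}
If $X^u=X_j/X_i$, then $X_j\alpha_H=0$ and $X_i\beta_L=0$ in $B$. Moreover $2|C|>r+r_{l-2}$.
\end{lemm}
\begin{proof}
Let $\mathcal C$ be the set of monomials $\alpha_h/X_i=\beta_h/X_j$, $h\in C$. Let $\mathcal C'$ be its complement among the monomials of $B^{l-1}$, so that $|\mathcal C'|\leq2\kappa$. Call {\it defect} a nonzero product $X_j\alpha_h$ with $h\in H$, or $X_i\beta_h$ with $h\in L$. By (\ref{eqcut}), a defect kills $\mathcal C$.

If $l<d/2$, then $L=H=\emptyset$. Let $l=d/2$. A reduced monomial of degree $l+1$ kills at most $N$ monomials of degree $l-1$, and at most one if $l=2$. This is less than $r-2$, so there is no defect. If $l\geq3$, this forces $L=H=\emptyset$. If $l=2$, then $N\geq6$ and $2|C|\geq2N-4>N+1$. If $l=d=3$, a defect would give $|\mathcal C'|\geq\binom{N-4}2>2\kappa$, and we have $2|C|\geq6r/5>r+N$.

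Now let $l=d\geq4$, and let $\nu$ be the number of indices which give a defect. The other elements of $\alpha_H$ and $\beta_L$ have the form $X_j^{d-2}\gamma$ and $X_i^{d-2}\gamma'$, with $\gamma,\gamma'$ quadratic. At most $2(N-1)$ of them are divisible by $X_iX_j$. The rest give two sets of quadratic monomials in $N-2$ variables with zero product. If both sets are nonempty, each has at most $N-2$ elements. So in all cases their total cardinality is at most $\binom{N-1}2$, and
\begin{equation}\label{equpper}
|\mathcal C'|=|L|+|H|\leq\kappa+N-1+\nu.
\end{equation}
By (\ref{eqs}), it now suffices to prove that $\nu=0$.

Suppose that there is a defect, say $X_j\alpha_h$. By Clements--Lindstr\"om and (\ref{eqb}), it fails to kill at least $s-(N-1)-b$ monomials of $B^{d-1}$. These lie in $\mathcal C'$, as do the $N-1$ multiples of $X_j^{d-2}$, which it kills. So $s-b\leq|\mathcal C'|\leq2\kappa$. This is impossible unless $(d,N)=(5,5)$ or $(4,8)$, where $(s-b,2\kappa)$ equals $(16,20)$ and $(52,56)$ respectively.

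In these two cases, the common annihilator of two distinct monomials of $B^{d+1}$ has codimension at least $21$, respectively $50$, in $B^{d-1}$, as one computes on the first two monomials. Adding $N-1$ as above, we see that each of $H$ and $L$ gives at most one defect. Then (\ref{equpper}) leaves only the possibility $(d,N)=(5,5)$, $\nu=2$, $|\mathcal C'|=16$. But if the two defects are distinct, $|\mathcal C'|\geq21$. If they are equal, they are divisible by $X_iX_j$, and $|\mathcal C'|\geq12+8$.
\end{proof}

\subsection{Proof of Theorem \ref{theorec}}

\begin{proof}[Proof of Proposition \ref{propoly}]
Put $\delta(x,y)=v(\tau(x,y))$, and $\delta(x,cx)=v(c)$. There is a subspace of codimension $\leq\kappa$ in $V_2$ whose nonzero elements satisfy
\begin{equation}\label{eqdelta}
xP\neq0,\qquad v(yP)\geq v(xP)+\delta(x,y).
\end{equation}
For independent $x,y$, this is the span of the $P_h$ with $h\in C\cup H$. Using $L\cup C$, we get the same statement with $x,y$ exchanged and $\delta$ replaced by $-\delta$. By (\ref{eqkappa}), any three such subspaces have a nonzero intersection. It follows that $\delta$ is independent of the choices made, that $\delta(x,y)+\delta(y,z)=\delta(x,z)$, and that $\delta(x+y,x)$ and $\delta(x+y,y)$ cannot both be positive. Hence $\delta(x,y)=v'(y)-v'(x)$ for a norm $v'$ on $V_1$. Let $x_0,\ldots,x_n$ be an orthogonal basis for $v'$.

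Let $u_{ij}$ be the exponent of $X$ in $\tau(x_i,x_j)$. It is determined by $\delta(x_i,x_j)$, so $u_{ij}=u_{0j}-u_{0i}$. It is nonzero for $i\neq j$. Indeed, if $\tau(x_i,x_j)=ct^e$, then $z=x_j-ct^ex_i$ satisfies $v(zP)>v(x_iP)+e$ for the nonzero $P$ in a subspace of codimension $\leq2\kappa$. Together with (\ref{eqdelta}) for $(z,x_i)$, this gives $v'(z)>v'(x_j)$, contradicting orthogonality.

By Lemma \ref{leroot}, the denominator of $X^{u_{0j}}$ divides more than $(r+r_{l-2})/2$ of the leading monomials of $x_0V_2$. There are at most $r$ of these, and at most $r_{l-2}$ are divisible by two given variables. So this denominator does not depend on $j\neq0$. After renumbering and rescaling the $x_i$, we therefore have
$$\tau(x_i,x_j)=c_{ij}X_j/X_i,\qquad c_{ij}\in k^*,\ c_{0j}=1.$$
Lemma \ref{leroot} now shows that
\begin{equation}\label{eqkoszul}
v(X_i\cdot x_jP-c_{ij}X_j\cdot x_iP)>\min\,(\epsilon_i+v(x_jP),\ \epsilon_j+v(x_iP))
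\end{equation}
whenever the right side is finite. Indeed, this holds for each vector of the orthogonal basis attached to $(x_i,x_j)$, hence for all $P\in V_2$.

Write $\min_{|\mu|=l}(v(\phi(x^\mu))-\epsilon\cdot\mu)=e+\epsilon\cdot w$, where $w\in\mathbb{Z}^N$ has sum zero. Let $b_\mu t^eX^{\mu+w}$ be the leading term of $\phi(x^\mu)$ if the minimum is attained at $\mu$, and put $b_\mu=0$ otherwise. By (\ref{eqkoszul}), for $i\neq j$,
$$b_\mu\neq0,\quad\mu_i>0,\quad\mu_j+w_j<d-2\quad\Longrightarrow\quad b_{\mu-\ee_i+\ee_j}=c_{ij}b_\mu.$$
If $w_i<0$, then $\mu_i>0$ whenever $b_\mu\neq0$. As $l<(N-1)(d-2)$, we could then decrease $\mu_i$ indefinitely. So $w=0$, and $b_\mu\neq0$ exactly when $X^\mu$ is reduced. Comparing three reduced exponents $\nu+\ee_0$, $\nu+\ee_i$, $\nu+\ee_j$ gives $c_{ij}=1$, so the nonzero $b_\mu$ are all equal. After rescaling $\phi$, we thus have
$$\eta=\min_\mu\,(v(\phi(x^\mu)-X^\mu)-\epsilon\cdot\mu)>0.$$

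We finish as in Lemma \ref{lelift}. If $\eta$ is finite, the terms of order $\eta$ in the differences $\phi(x^\mu)-X^\mu$ define a multihomogeneous map $t^eD$, with $D:S^l\rightarrow B^l$. As $\phi(x^\mu)\phi(x^\nu)$ depends only on $\mu+\nu$, so does $D(X^\mu)X^\nu+X^\mu D(X^\nu)$. By Lemma \ref{lesym}(c), $D=\xi+c$, where we may take $\xi$ and $c$ of the same multidegree as $D$. Applying $1-t^e\xi$ to the basis $(x_i)$ and multiplying $\phi$ by $1-t^ec$ increases $\eta$. In the limit, $\phi(x^\mu)=X^\mu$ for all $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorec}]
The set of $f$ for which the conclusion fails is constructible. If it is dense, it contains an $f$ which is close to Fermat and satisfies Lemma \ref{legeneral}(a), and we may take $f'$ and the isomorphism $\mu_{f'}\cong\mu_f$ to be defined over $\KK$.

By Lemma \ref{lesym}(b), an isomorphism between the multiplication maps in degrees $(i,j)$, with $i<j$, induces one in degrees $(j-i,i)$. Euclid's algorithm leads from $(a,d)$ to $(l,l)$. By the same lemma, the two isomorphisms $R'^{\,l}\cong R^l$ so obtained are proportional. Proposition \ref{propoly} shows that they are induced, up to scalars, by some $g\in\GL_N$. The multiplication maps are surjective, so going back up the algorithm we find that the same is true in degree $d$. Hence $gJ^d_{f'}=J^d_f$, and $gJ_{f'}=J_f$ by Macaulay duality. By Lemma \ref{legeneral}(a), $gf'$ is proportional to $f$, a contradiction.
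\end{proof}

\section{Proof of Theorem \ref{theomain}}\label{secproof}

\subsection{Canonical coordinates}\label{seccan}

Assume that $k$ has characteristic $p>0$. Let $f\in U(k)$ be {\it ordinary}, in the sense that the Newton and Hodge polygons of $X_f$ agree. Let $\mathcal O=k[[s_1,\ldots,s_m]]$ be the complete local ring of a slice at $f$ transverse to the orbit. Its tangent space is $R^d_f$. Up to a change of coordinates, every formal deformation of $f$ is pulled back from $\mathcal O$.

Put $A=W(k)[[s_1,\ldots,s_m]]$, with the Frobenius lift $\varphi(s_j)=s_j^p$. The Hodge cohomology of a family of smooth hypersurfaces is locally free, and its Hodge spectral sequence degenerates \cite[1.5]{sga}. So the primitive crystalline cohomology of our family is a free $A$-module $H$, with a connection $\nabla$ and a horizontal map $F:\varphi^*H\rightarrow H$. We use two standard facts.

\begin{enumerate}
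\item (Mazur--Ogus, \cite[8.26]{ogus}.) The image modulo $p$ of $M^j=F^{-1}(p^jH)$ is $\varphi^*\Fil^j$, where $\Fil$ is the Hodge filtration of $H/pH$.
\item (\cite[\S\S1.2--1.3]{deligne}, \cite[2.4.2]{katzslope}.) There is an increasing filtration of $H$ by sub-$F$-crystals $H_j$, whose reduction modulo $p$ is opposite to $\Fil$, such that $H_j/H_{j-1}=\Lambda_j\otimes_{\mathbb{Z}_p}A$. Here $\Lambda_j$ is the free $\mathbb{Z}_p$-module of horizontal sections on which $F$ acts by $p^j$.
\end{enumerate}

Choose $i$ so that the pieces ${\rm Gr}^{i+1}_{\Fil}$ and ${\rm Gr}^i_{\Fil}$ at the closed point are $R_f^a$ and $R_f^{a+d}$. The following is Deligne's construction \cite[\S1.4]{deligne}, applied to $H_{i+1}/H_{i-1}$. We include the argument to make clear that it needs no assumption on $p$.

\begin{lemm}\label{lecan}
Let $(b_\alpha)$ and $(c_\beta)$ be bases of $\Lambda_{i+1}$ and $\Lambda_i$. There are lifts $\tilde b_\alpha\in H_{i+1}/H_{i-1}$ and series $Q_{\alpha\beta}\in A$ with constant term $1$ such that
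$$\nabla\tilde b_\alpha=\sum_\beta d\log Q_{\alpha\beta}\otimes c_\beta.$$
Let $q_{\alpha\beta}\in\mathcal O$ be the reduction of $Q_{\alpha\beta}$. The linear forms $\theta_{\alpha\beta}=dq_{\alpha\beta}(0)$ on $R^d_f$ are, up to a common sign, the matrix coefficients of $\mu_f$. In particular, the $q_{\alpha\beta}-1$ generate the maximal ideal of $\mathcal O$.
\end{lemm}
\begin{proof}
Lift $b_\alpha$ to an element $\tilde b_\alpha\in H_{i+1}$ which lies in $\Fil^{i+1}$ modulo $p$. By the two facts above and Nakayama's lemma, $\varphi^*H=M^{i+1}+\varphi^*H_i$, and so $\varphi^*\tilde b_\alpha\in M^{i+1}+p\,\varphi^*H_i$. Modulo $H_{i-1}$, we therefore have
$$F\varphi^*\tilde b_\alpha=p^{i+1}\Big(\tilde b_\alpha+\sum_\beta g_{\alpha\beta}c_\beta\Big),\qquad\nabla\tilde b_\alpha=\sum_\beta\omega_{\alpha\beta}\otimes c_\beta,$$
with $g_{\alpha\beta}\in A$ and closed forms $\omega_{\alpha\beta}$. Dropping the indices, the horizontality of $F$ reads $\varphi^*\omega=p\omega+p\,dg$. Let $Q$ be the series with coefficients in $W(k)[1/p]$ such that $Q(0)=1$ and $d\log Q=\omega$. Then $\varphi(Q)/Q^p=\exp(p(g-g(0)))\in1+pA$, so $Q\in A$ by Dwork's lemma.

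Modulo $p$, the matrix $(\omega_{\alpha\beta})$ represents the map ${\rm Gr}^{i+1}_{\Fil}\rightarrow\Omega^1\otimes{\rm Gr}^i_{\Fil}$ induced by $\nabla$. This map is cup product with the Kodaira--Spencer class \cite[1.4.1.7]{katzalg}, so Lemma \ref{leivhs} applies. Finally, the $\theta_{\alpha\beta}$ span $(R^d_f)^*$ by Macaulay duality.
\end{proof}

\subsection{The case of positive characteristic}

We may enlarge $K$. Adjoining the entries of a generic matrix and changing coordinates, we may assume that the coefficients of $f$ are algebraically independent. Spread out $f$ and $f'$ to morphisms $Z\rightarrow U$, where $Z$ is a smooth variety over a finite field, with function field $K$. The first morphism is dominant.

{\it Step 1: the isogeny.} In every characteristic, and with the sole exception of cubic surfaces, the geometric monodromy of the universal smooth hypersurface of degree $d\geq3$ is Zariski dense in the symplectic or orthogonal group of the primitive cohomology \cite[Theorem 11.4.9]{katzsarnak}. The image of $\pi_1(Z)$ has finite index in $\pi_1(U)$. So the $\ell$-adic sheaf on $Z$ attached to $f$ is absolutely irreducible.

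The primitive crystalline cohomologies of the two families define overconvergent $F$-isocrystals $\mathcal E,\mathcal E'$ on $Z$ \cite{lazda}. By \cite{katzmessing} and our hypothesis, they have the same characteristic polynomials of Frobenius as this sheaf at all closed points. By \cite[Theorem 3.3.1]{kedlaya}, such companions of an irreducible sheaf are irreducible, and two of them in the same category are isomorphic. Thus $\mathcal E\cong\mathcal E'$.

{\it Step 2: its effect on canonical coordinates.} Let $k=\overline K$, and let $z\in Z(k)$ be the tautological point, whose fibers are $X_{f,\overline K}$ and $X_{f',\overline K}$. A generic hypersurface is ordinary \cite{illusie}. So $f$ is ordinary, and then so is $f'$. We apply Section \ref{seccan} to both, using primes for the objects attached to $f'$.

Let $\mathcal O_z$ be the complete local ring of $Z_k$ at $z$, and let $A_z$ be a power series ring over $W(k)$ lifting it. Lift the maps $\mathcal O\rightarrow\mathcal O_z\leftarrow\mathcal O'$ to maps $A\rightarrow A_z\leftarrow A'$ preserving the origins. Step 1 gives an isomorphism
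$$\psi:H\otimes A_z[1/p]\rightarrow H'\otimes A_z[1/p]$$
compatible with $\nabla$ and $F$. It respects the slope filtrations, and induces isomorphisms $\Lambda_j[1/p]\cong\Lambda_j'[1/p]$. By the theory of elementary divisors, we can choose the bases in Lemma \ref{lecan} so that
$$\psi(b_\alpha)=p^{u_\alpha}b'_\alpha,\qquad\psi(c_\beta)=p^{w_\beta}c'_\beta.$$
Write $\psi(\tilde b_\alpha)=p^{u_\alpha}\tilde b'_\alpha+\sum_\beta h_{\alpha\beta}c'_\beta$ with $h_{\alpha\beta}\in A_z[1/p]$. Applying $\nabla$ gives
$$p^{w_\beta}\,d\log Q_{\alpha\beta}=p^{u_\alpha}\,d\log Q'_{\alpha\beta}+dh_{\alpha\beta}.$$
We multiply by a large power of $p$, integrate, exponentiate and reduce modulo $p$. The term coming from $h_{\alpha\beta}$ disappears, and we obtain in $\mathcal O_z$
\begin{equation}\label{eqq}
q'_{\alpha\beta}-1=(q_{\alpha\beta}-1)^{p^{e_{\alpha\beta}}},\qquad e_{\alpha\beta}=w_\beta-u_\alpha.
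\end{equation}

Let $\mathfrak a$ and $\mathfrak a'$ be the ideals of $\mathcal O_z$ generated by the maximal ideals of $\mathcal O$ and $\mathcal O'$. They define the fibers through $z$ of the two maps from $Z_k$ to the moduli space. By Lemma \ref{lecan} and (\ref{eqq}), they have the same radical, hence the same height $m$. So $X_{f'}$ is generic too. The conditions in Theorems \ref{theostable} and \ref{theorec} are $\GL_N$-invariant and defined over the prime field, so they hold for every generic form. In particular, $\mu_f$ and $\mu_{f'}$ are stable.

{\it Step 3: the exponents $e_{\alpha\beta}$ are all equal.} Choose a regular quotient $\overline{\mathcal O}$ of $\mathcal O_z$, of dimension $m$, in which $\mathfrak a$ and $\mathfrak a'$ have finite colengths $\nu$ and $\nu'$. For a set $I$ of $m$ pairs $(\alpha,\beta)$, put $e(I)=\sum_Ie_{\alpha\beta}$. Call $I$ a {\it basis for $f$} if the $\theta_{\alpha\beta}$ indexed by $I$ are independent, and define bases for $f'$ similarly.

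If $I$ is a basis for $f$, the $q_{\alpha\beta}-1$ indexed by $I$ generate $\mathfrak a$, and form a regular sequence in $\overline{\mathcal O}$. By (\ref{eqq}), the corresponding $q'_{\alpha\beta}-1$ generate an ideal of colength $p^{e(I)}\nu$. This ideal is contained in $\mathfrak a'\overline{\mathcal O}$, so $p^{e(I)}\nu\geq\nu'$. Symmetrically, $p^{-e(I')}\nu'\geq\nu$ if $I'$ is a basis for $f'$. Hence
\begin{equation}\label{eqflock}
e(I)\geq e(I').
\end{equation}

Filter $R^a_f$ and $R^{a+d}_f$ by giving $b_\alpha$ the weight $u_\alpha$ and $c_\beta$ the weight $w_\beta$. Put
$$\Fil^cR^d_f=\bigcap_{e_{\alpha\beta}<c}{\rm Ker}\,\theta_{\alpha\beta}.$$
These filtrations are compatible. Select a basis $I$ for $f$ greedily, in increasing order of $e_{\alpha\beta}$. Then the mean weight of $R^d_f$ is $e(I)/m$, and (\ref{eqHM}) gives
$$e(I)\leq m(\overline w-\overline u),$$
with equality only if the $u_\alpha$ are all equal and the $w_\beta$ are all equal. The same argument for $f'$, with the weights $-u_\alpha$ and $-w_\beta$, gives a basis $I'$ with $e(I')\geq m(\overline w-\overline u)$. By (\ref{eqflock}), equality holds. So $e_{\alpha\beta}=e$ is independent of $(\alpha,\beta)$.

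{\it Step 4: conclusion.} By symmetry we may assume $e\geq0$. The maps from $\mathcal O$ and $\mathcal O'$ to $\overline{\mathcal O}$ are finite, hence injective, since all three rings are regular of dimension $m$. Their images are topologically generated over the perfect field $k$ by the $q_{\alpha\beta}$ and by the $q'_{\alpha\beta}$. By (\ref{eqq}), the $p^e$-th power map is therefore a semilinear isomorphism $\mathcal O\rightarrow\mathcal O'$ sending $q_{\alpha\beta}$ to $q'_{\alpha\beta}$. On cotangent spaces, it sends $\theta_{\alpha\beta}$ to $\theta'_{\alpha\beta}$. This means that $\mu_{f'}\cong\mu_{f^{(e)}}$. As $f^{(e)}$ is generic, Theorem \ref{theorec} shows that $X_{f'}$ is projectively equivalent to $X_{f^{(e)}}$. \qed

\subsection{The case of characteristic zero}

As before, we may spread out $f$ and $f'$ over an integral scheme $Z$ with function field $K$, smooth over $\mathbb{Z}[1/d\ell]$, in such a way that $f:Z\rightarrow U$ is smooth. Let $\xi$ be a generic point of a closed fiber of $Z$ over $\mathbb{Z}$. By the previous section, $f'_\xi$ is equivalent to $f_\xi^{(e)}$ for some $e$. So the map $\GL_N\times Z\rightarrow U$ defined by $f'$ is dominant in almost all characteristics. It is then dominant in characteristic $0$, and after shrinking $Z$ it is smooth.

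The Kodaira--Spencer maps of both families are now nonzero at every such $\xi$. The equivalence between $f'_\xi$ and $f_\xi^{(e)}$ is defined over a separable extension of the residue field if $e>0$, because stabilizers are \'etale. The Kodaira--Spencer map of $f'$ would then vanish. The case $e<0$ is excluded in the same way, so $e=0$.

The set of points of $Z$ at which $f$ and $f'$ are geometrically equivalent is constructible, and contains all the points $\xi$. It therefore contains the generic point of $Z$. This completes the proof of Theorem \ref{theomain}. \qed

\end{document}
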